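# Round limit sets need not minimize Hausdorff dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that, on an acylindrical 3-manifold, the hyperbolic structure with totally geodesic boundary minimizes the Hausdorff dimension of the limit set. This structure can have dimension arbitrarily close to 2 while another convex cocompact structure on the same manifold has dimension below 1.31. In our examples it is not even a critical point of the dimension. We also show that 1.31 cannot be replaced by 1.1.

## 1. Introduction

Let $M$ be a compact orientable hyperbolic 3-manifold with nonempty totally geodesic boundary. Its holonomy group $G<\mathrm{PSL}_2\mathbb C$ is convex cocompact, and its limit set is a Sierpiński carpet whose complementary components are round discs. We call such a group *round*. By theorems of Thurston and Mostow, the deformation space of a convex cocompact acylindrical 3-manifold contains exactly one round group.

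Write $QC(G)$ for the quasiconformal deformation space of $G$, and $\delta$ for the Hausdorff dimension of the limit set. Canary, Minsky and Taylor studied the infimum of $\delta$ over all hyperbolic structures on the interior of $M$, and proved that it lies strictly between 1 and 2. The following conjecture identifies this infimum; see [CMT, §7].

**Conjecture.** *The round structure minimizes $\delta$. Equivalently, it maximizes the bottom $\lambda_0=\delta(2-\delta)$ of the spectrum of the Laplacian.*

**Previous results.** The quasi-Fuchsian analogue is Bowen's theorem [Bo]. In that setting, Bridgeman [Br] excluded local maxima of $\delta$, and Bridgeman, Canary and Sambarino [BCS] excluded non-Fuchsian critical points in an explicit neighbourhood of the Fuchsian locus.

In the acylindrical case, the round structure is known to minimize the volume of the convex core (Storm [St]), the renormalized volume (Vargas Pallete; Bridgeman–Brock–Bromberg [BBB]) and the dual volume (Mazzoli [Mz]). For the dimension itself, Douba, Sambarino and Vargas Pallete [DSV] recently studied local minimality in examples where symmetry forces the round structure to be a critical point. We know of no earlier counterexample to the conjecture.

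**New results.** Let $\alpha=1.3056\ldots$ be the Hausdorff dimension of the Apollonian gasket [Mc2].

**Theorem A.** *For every $d\in[\alpha,2]$ and $\varepsilon>0$ there is a round group $G$ such that:*

1. *$|\delta(G)-d|<\varepsilon$;*
2. *some $G'\in QC(G)$ has $\delta(G')<\alpha+\varepsilon$;*
3. *$G$ is not a critical point of $\delta$ on $QC(G)$.*

Thus the conjecture fails both globally and locally. Taking $d=2$, the round structure can have $\lambda_0$ arbitrarily close to 0 while a deformation has $\lambda_0>0.9$. Recall that $\lambda_0\le1$ always.

Theorem A follows from a result that transfers the behaviour of $\delta$ from arbitrary convex cocompact groups to round ones. For an $F$-invariant Beltrami coefficient $\mu$ of norm less than 1, let $w^\mu$ be the normalized solution of the Beltrami equation, and put $F^\mu=w^\mu F(w^\mu)^{-1}$. Define
$$\sigma(F)=\sup_{\|\mu\|_\infty\le1}\left|\frac{d}{dt}\Big|_{t=0}\log\delta(F^{t\mu})\right|\qquad(t\in\mathbb R).$$
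Then $F$ is a critical point of $\delta$ exactly when $\sigma(F)=0$.

**Theorem B.** *Let $F<\mathrm{PSL}_2\mathbb C$ be torsion-free and convex cocompact, with $\alpha<\delta(F)<2$. Let $F'\in QC(F)$ and $\varepsilon>0$. Then there are a round group $G$ and $G'\in QC(G)$ with*
$$|\delta(G)-\delta(F)|<\varepsilon,\qquad \delta(G')<\max\{\alpha,\delta(F')\}+\varepsilon,\qquad \sigma(G)>\sigma(F)-\varepsilon .$$

The constant $\alpha$ in part 2 of Theorem A cannot be lowered much.

**Proposition C.** *If $G$ is round, then $\delta(G')>1.1$ for every $G'\in QC(G)$.*

**Method.** To detect a nonzero derivative we use the idea behind the metric of He and Nie [HN], which goes back to Bridgeman–Taylor [BT, Br] and Ransford [Ra]. Under a deformation, the entropy of a fixed equilibrium state is constant and its Lyapunov exponent is harmonic. This gives a positive harmonic function touching $1/\delta$ from above. We deduce a derivative estimate whose error term is independent of the group. It can therefore be used while the topology of the manifold changes.

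The examples are built from a circle packing of Brooks on the conformal boundary of $F$. We refine the dual packing by the Apollonian rule, adjoin the reflections in the resulting circles, and remove the cusps by orbifold Dehn filling. Refinement only adds copies of one fixed polyhedron, which is the source of the constant $\alpha$. The construction uses limits and gives no bound on the size of the examples.

## 2. Background

Discrete subgroups of $\mathrm{Isom}(\mathbb H^3)$ may contain torsion and reflections. For a finitely generated discrete group $\Gamma$, let $\delta(\Gamma)$ be its critical exponent and put $\delta^+=\max\{1,\delta\}$. Let $\lambda_0(\Gamma)$ be the infimum of the Rayleigh quotient $\int|\nabla f|^2/\int f^2$ on $H^1(\mathbb H^3/\Gamma)$. We identify functions on the quotient with invariant functions on $\mathbb H^3$. Both $\delta$ and $\lambda_0$ are unchanged on passing to a subgroup of finite index, and $\delta$ is monotone under inclusion.

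A *base group* is a non-elementary, torsion-free, convex cocompact group $F<\mathrm{PSL}_2\mathbb C$ with nonempty domain of discontinuity $\Omega(F)$. It acts freely, properly and cocompactly on $X_F=\mathbb H^3\cup\Omega(F)$.

We use the following known results.

**(F1)** We have $\lambda_0=\delta^+(2-\delta^+)$ [Su2]. For a non-elementary geometrically finite group of infinite covolume, the limit set has Hausdorff dimension $\delta<2$ [Su1]. In a base group, the number of conjugacy classes of translation length at most $T$ is $e^{(\delta+o(1))T}$ [Ro].

**(F2)** Let $F$ be a base group. Then $\delta$ is real analytic on the connected manifold $QC(F)$ [Ru, BCLS]. Suppose representations $\rho_j$ of $F$ converge to the inclusion. For large $j$, they are isomorphisms onto groups $F_j\in QC(F)$, and they are induced by homeomorphisms of the closed ball converging uniformly to the identity [Ma, DE]. In particular, $\delta(F_j)\to\delta(F)$.

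By proper discontinuity and cocompactness, this has two consequences for large $j$.

- Let compact sets $K_j,K_j'$ converge to compact sets $K,K'\subset X_F$. Then $K_j,K_j'\subset X_{F_j}$. Moreover, for all $g\in F$, if $\rho_j(g)K_j$ meets $K_j'$, then $gK$ meets $K'$.
- If the $F$-translates of an open set $O\Subset X_F$ cover $X_F$, then its $F_j$-translates cover $X_{F_j}$.

**(F3)** The map $w^\mu$ depends holomorphically on $\mu$. If $\mu_j\to\mu$ in measure and $\sup_j\|\mu_j\|_\infty<1$, then $w^{\mu_j}\to w^\mu$ uniformly on the sphere [AB].

**(F4)** The barycentric extension to $\mathbb H^3$ depends continuously on the boundary map and is natural under all of $\mathrm{Isom}(\mathbb H^3)$. For each $L>1$ there is $\tau\in(0,1)$ such that the extension of $w^\mu$ is an $L$-bi-Lipschitz diffeomorphism whenever $\|\mu\|_\infty\le\tau$ [DE, §11].

**(F5)** Call a base group $F$ *packable* if $\Omega(F)$ carries an $F$-invariant packing by closed round discs, with finitely many orbits, all of whose interstices are triangles. Packable groups are dense in the deformation space of any base group (Brooks [Bk]; see also [FPS, §2]).

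**(F6)** Let $\Pi<\mathrm{PSL}_2\mathbb C$ be a torsion-free nonuniform lattice, and choose a primitive peripheral element $a_i$ for each cusp. Near the inclusion, the functions $\operatorname{tr}^2\rho(a_i)$ are holomorphic coordinates on the space of representations modulo conjugation (Thurston; see [MP, Theorem 1.1]). The conjugation action is free and proper there.

**(F7)** A base group isomorphic to a round group $G$ belongs to $QC(G)$, possibly after conjugation by a reflection. Indeed, the two compact Kleinian manifolds are homeomorphic by Johannson's theorem for acylindrical manifolds [Jo], so Marden's isomorphism theorem [Ma] applies.

## 3. A uniform derivative estimate

**Lemma 1.** *Let $G$ be a base group and $\mu$ a $G$-invariant Beltrami coefficient with $\|\mu\|_\infty\le1$. For $0<t<1$,*
$$\sigma(G)\ \ge\ \frac1t\left(\frac{\delta(G)}{\delta(G^{t\mu})}-1\right)-\frac{2t}{1-t}.$$

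*Proof.* For $z$ in the unit disc, put $\delta(z)=\delta(G^{z\mu})$. For $\gamma\ne1$, let $\ell_z(\gamma)$ be the translation length of the corresponding element of $G^{z\mu}$. It is the logarithm of the modulus of a holomorphically varying multiplier, so it is positive and harmonic in $z$.

Let $R_T$ be the set of nontrivial conjugacy classes with $\ell_0\le T$, and set
$$H_T(z)=\frac1{T\,\#R_T}\sum_{\gamma\in R_T}\ell_z(\gamma).$$
Since $H_T(0)\le1$, Harnack's theorem gives a sequence $T\to\infty$ along which $H_T$ converges to a harmonic function $H\ge0$ with $H(0)\le1$.

Fix $z$ and $0<a<\delta(0)/\delta(z)$. By (F1), the number of classes with $\ell_z\le aT$ is $o(\#R_T)$. Hence $H(z)\ge a$. It follows that
$$H(z)\ge\frac{\delta(0)}{\delta(z)},\qquad H(0)=1 .$$
The two sides of the inequality agree at 0, so their derivatives agree there.

Write $H(z)=1+\operatorname{Re}\sum_{n\ge1}c_nz^n$. We have just shown that $\operatorname{Re}c_1\le\sigma(G)$. Since $H\geq 0$, Carathéodory's inequality gives $|c_n|\le2$. Therefore
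$$\frac{\delta(0)}{\delta(t)}\le H(t)\le1+t\,\sigma(G)+\frac{2t^2}{1-t}.\qquad\blacksquare$$

## 4. Patterns of discs

### Patterns and their groups

Let $F$ be a base group and $k\in\{4,5,\dots,\infty\}$. A *pattern of order $k$* for $F$ is a nonempty $F$-invariant family $\mathcal D$ of closed round discs in $\Omega(F)$, with finitely many orbits, such that:

- each disc meets exactly three others, called its *neighbours*;
- no point lies in three discs;
- if $k<\infty$, the complement of two neighbours is a lens of angle $\pi/k$, and if $k=\infty$, neighbours are externally tangent.

Since $F$ is torsion-free, it acts freely on the discs and on the unordered pairs of neighbours.

Let $\widehat D\subset X_F$ be the closed half-space over $D$. These half-spaces form a locally finite family in $X_F$. No point lies in three of them: in the Klein model, a nonempty intersection of three affine half-spaces of $\mathbb R^3$ is unbounded, so it meets the sphere if it meets the ball.

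Let $Q=Q(\mathcal D)$ be the closure in $\mathbb H^3$ of $\mathbb H^3\setminus\bigcup\widehat D$, and let $r_D$ be the reflection in $\partial D$. By Poincaré's polyhedron theorem, the $r_D$ generate a Coxeter group $W$ with fundamental domain $Q$. Since $F$ preserves $Q$, the group
$$\Gamma(\mathcal D)=\langle W,F\rangle=W\rtimes F$$
is discrete, and its quotient is $Q/F$.

Intersecting $Q$ with a Dirichlet polyhedron for $F$ gives a finite-sided fundamental polyhedron $P$. Thus $\Gamma(\mathcal D)$ is geometrically finite. If $k<\infty$, it is convex cocompact. Indeed, the mirrors through any point of $\overline Q\cap X_F$ generate a finite group, whose translates of $\overline Q$ cover a neighbourhood of that point. Hence $\overline P$ contains no limit point.

Let $V$ be the interior of $\overline P\cap\widehat{\mathbb C}$ in the sphere. The translates of $V$ under $\Gamma(\mathcal D)$ are disjoint. They cover the domain of discontinuity up to countably many arcs, so their union has full measure by (F1).

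If $\nu$ is $\Gamma(\mathcal D)$-invariant and $\|\nu\|_\infty<1$, then $w^\nu$ conjugates each $r_D$ to a reflection. Thus $w^\nu\mathcal D$ is a pattern of the same order for $F^\nu$, with group $\Gamma(\mathcal D)^\nu$. Real multiples of invariant coefficients are invariant, even in the presence of reflections.

An *isomorphism* of patterns is an isomorphism of base groups together with an equivariant bijection of discs preserving neighbours. We allow the orders to differ. If the orders agree, it induces an isomorphism of the groups $\Gamma(\mathcal D)$ that matches their orientation-preserving subgroups.

We write $\mathcal D_j\to\mathcal D$ if there are isomorphisms from $\mathcal D$ to $\mathcal D_j$ under which the images of each element of $F$ and of each disc converge to that element or disc.

### Apollonian refinement

Let $\mathcal D$ have order $\infty$. Each $D\in\mathcal D$ has three points of tangency $p_1,p_2,p_3$. There is a unique triple of mutually tangent discs $D_1,D_2,D_3\subset D$ with $D_i$ tangent to $\partial D$ at $p_i$. Replacing every disc by its three children gives a pattern $\mathcal D^{(1)}$ of order $\infty$. Iterating gives $\mathcal D^{(n)}$. Children are indexed by ordered pairs of neighbours, so isomorphic patterns have isomorphic refinements.

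The closure of $\mathbb H^3\cap(\widehat D\setminus\bigcup_i\widehat D_i)$ is bounded by four mutually tangent planes. Call it a *block*. The reflections in its faces generate a copy of the Apollonian group, whose limit set is the Apollonian gasket. Extending functions by reflection and applying (F1), we get
$$\int_B|\nabla f|^2\ge\lambda_\alpha\int_Bf^2,\qquad \lambda_\alpha:=\alpha(2-\alpha)=0.9065\ldots,\tag{1}$$
for every block $B$ and every $f\in H^1(B)$. No boundary condition is imposed on $f$.

All descendants of $D$ are bounded by mirrors of this same Apollonian group, because reflection in $\partial D_i$ carries the other three circles to the children of $D_i$. The mirrors are locally finite in $\mathbb H^3$, so the diameters of the descendants tend to zero. Each descendant meets the gasket, which is a closed null set. Hence the total area of the $n$th generation tends to zero.

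The discs of $\mathcal D$ have disjoint interiors, so their areas are summable and only finitely many exceed a given diameter. Therefore, in the spherical metric,
$$\sup_{D\in\mathcal D^{(n)}}\operatorname{diam}D\to0,\qquad \operatorname{area}\bigcup_{D\in\mathcal D^{(n)}}D\to0.\tag{2}$$

For an $F$-invariant coefficient $\nu$, let $\nu^{(n)}$ be the unique $\Gamma(\mathcal D^{(n)})$-invariant coefficient that equals $\nu$ outside the discs of $\mathcal D^{(n)}$. Then $\|\nu^{(n)}\|_\infty\le\|\nu\|_\infty$. If $\|\nu\|_\infty<1$, then (2) and (F3) give
$$w^{\nu^{(n)}}\to w^\nu\quad\text{uniformly.}\tag{3}$$

## 5. Spectral estimates

**Lemma 2.** *Let $\mathcal D_j\to\mathcal D$, with base groups $F_j$ and polyhedra $Q_j$. For each $\eta>0$ there are a compact set $Z\subset\mathbb H^3$ and a constant $A$ such that, for all large $j$ and all $f\in H^1(Q_j/F_j)$,*
$$\int_{Q_j/F_j}|\nabla f|^2\ge(1-\eta)\int_{Q_j/F_j}f^2-A\int_{Z\cap Q_j}f^2 .$$

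*Proof.* Work in the ball model. Choose smooth functions $\psi_1,\dots,\psi_p$ on the closed ball, with compact supports $S_i\subset X_F$, such that:

- each $S_i$ is disjoint from its nontrivial $F$-translates;
- each $S_i$ meets at most two half-spaces $\widehat D$, and if it meets two, they belong to neighbours;
- the $F$-translates of $\{\sum_i\psi_i^2>1\}$ cover $X_F$.

By (F2), these properties hold for $F_j$ and $\mathcal D_j$ when $j$ is large. Also, the elements $g\in F$ for which $\rho_j(g)S_i$ meets some $S_l$ lie in a fixed finite set. Put
$$\chi_i=\psi_i\Big(\sum_l\sum_{g\in F_j}\psi_l^2\circ g\Big)^{-1/2}.$$
The Euclidean gradients of these functions are bounded independently of $j$. Their hyperbolic gradients therefore satisfy $|\nabla\chi_i(x)|\le b(1-|x|)$, with $b$ independent of $j$.

Since $\sum_{i,g}(\chi_i\circ g)^2=1$, we have the usual localization identity
$$\int_{Q_j/F_j}|\nabla f|^2=\sum_i\int_{Q_j}|\nabla(\chi_if)|^2-\sum_i\int_{Q_j}|\nabla\chi_i|^2f^2 .$$

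Extend $\chi_if$ by zero to the complement of the at most two half-spaces meeting $S_i$. This region is a fundamental domain for a finite reflection group or for a parabolic dihedral group. These groups have $\delta\le\frac12$, and hence $\lambda_0=1$. So the first sum is at least
$$\sum_i\int_{Q_j}\chi_i^2f^2=\int_{Q_j/F_j}f^2.$$

Take $Z=\{|x|\le r\}$ with $pb^2(1-r)^2\le\eta$. Each $S_i$ injects into $X_{F_j}/F_j$, so the second sum is at most $\eta\int_{Q_j/F_j}f^2+pb^2\int_{Z\cap Q_j}f^2$. ∎

A *ground state* of $\Gamma$ is a positive invariant solution of $-\Delta f=\lambda_0(\Gamma)f$ with $\int_{\mathbb H^3/\Gamma}f^2=1$.

If $\Gamma=\Gamma(\mathcal D)$ and $\lambda_0(\Gamma)<1$, a ground state exists. To see this, apply Lemma 2 to the constant sequence, with $\eta<1-\lambda_0$. A normalized minimizing sequence keeps definite mass on $Z$. By Rellich's theorem, a subsequence has a nonzero weak limit $f$ in $H^1$. The nonnegative form $\int(|\nabla f|^2-\lambda_0f^2)$ is weakly lower semicontinuous, so $f$ is a minimizer. Then $|f|$ is also a minimizer, and is therefore a smooth positive eigenfunction.

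**Lemma 3.** *Let $\Gamma$ and $\Gamma_j$ be discrete groups, and let $f_j$ be a ground state of $\Gamma_j$. Suppose that:*

*(a) each element of $\Gamma$ is a limit of elements of $\Gamma_j$;*

*(b) $\Gamma$ has a fundamental polyhedron with interior $U$ such that each compact subset of $U$ injects into $\mathbb H^3/\Gamma_j$ for large $j$;*

*(c) $\inf_j\int_Zf_j^2>0$ for some compact $Z\subset\mathbb H^3$.*

*Then $\liminf\lambda_0(\Gamma_j)\ge\lambda_0(\Gamma)$.*

*Proof.* Pass to a subsequence along which $\lambda_0(\Gamma_j)$ tends to its lower limit $\lambda$. By (b), the $f_j$ are bounded in $L^2$ on a fixed ball. By Harnack's inequality and elliptic estimates, a further subsequence converges smoothly on compact sets to a solution of $-\Delta f=\lambda f$.

This solution is nonzero by (c) and $\Gamma$-invariant by (a). By (b), $\int_Uf^2\le1$. Thus $\lambda$ is an $L^2$ eigenvalue on the complete orbifold $\mathbb H^3/\Gamma$, so $\lambda\ge\lambda_0(\Gamma)$. ∎

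The next statement is a version of the continuity theorem in [Mc1]. We include a proof because our groups have torsion.

**Proposition 4.** *If $\mathcal D_j\to\mathcal D$, then $\limsup\delta(\Gamma(\mathcal D_j))\le\delta^+(\Gamma(\mathcal D))$.*

*Proof.* Otherwise, by (F1), along a subsequence
$$\lambda_0(\Gamma(\mathcal D_j))\to\lambda<\lambda_0(\Gamma(\mathcal D))\le1.$$
Lemma 2 with $\eta=(1-\lambda)/2$ shows that the ground states satisfy (c) for large $j$. Condition (a) holds because the generators converge.

For (b), a compact subset of the interior of $P$ misses every $\widehat D$ and all of its own nontrivial $F$-translates. By (F2), the same holds for $\mathcal D_j$ and $F_j$ when $j$ is large. Lemma 3 now gives a contradiction. ∎

**Proposition 5.** *Let $\mathcal D$ be a pattern of order $\infty$ for $F$, and put $\Gamma_n=\Gamma(\mathcal D^{(n)})$.*

*(i) We have $\limsup\delta(\Gamma_n)\le\max\{\alpha,\delta(F)\}$.*

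*(ii) If $\delta(F)>\alpha$, there is $\tau\in(0,1)$ such that every $F$-invariant $\nu$ with $\|\nu\|_\infty\le\tau$ satisfies*
$$\limsup\delta\big(\Gamma_n^{\nu^{(n)}}\big)\le\delta^+(F^\nu).$$

*Proof.* Put $Q_n=Q(\mathcal D^{(n)})$. Up to a null set, $Q_n/F$ is the disjoint union of $Q_0/F$ and finitely many blocks. Apply (1) on each block. On $Q_0/F$, apply Lemma 2 with $\eta=1-\lambda_\alpha$. Adding gives
$$\int_{Q_n/F}|\nabla f|^2\ge\lambda_\alpha\int_{Q_n/F}f^2-A\int_{Z\cap Q_0}f^2\tag{4}$$
for all $f\in H^1(Q_n/F)$, with $A$ and $Z$ **independent of $n$**.

(i) If the assertion fails, then along a subsequence
$$\lambda_0(\Gamma_n)\to\lambda<\min\{\lambda_\alpha,\lambda_0(F)\}.$$
We apply Lemma 3 with $\Gamma=F$. Condition (a) holds because $F<\Gamma_n$. Condition (b) holds because the interiors of the $Q_n$ exhaust $\mathbb H^3$, by (2). Condition (c) follows from (4). Thus $\lambda\ge\lambda_0(F)$, a contradiction.

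(ii) Choose $L>1$ with $L^{16}\lambda_0(F)<\lambda_\alpha$, and take $\tau$ from (F4). Put $w_n=w^{\nu^{(n)}}$ and $\Gamma_n'=w_n\Gamma_nw_n^{-1}$. Let $\Phi_n$ be the barycentric extension of $w_n$.

An $L$-bi-Lipschitz map in dimension three changes Rayleigh quotients by a factor of at most $L^8$. Hence
$$\lambda_0(\Gamma_n')\le L^8\lambda_0(\Gamma_n)\le L^8\lambda_0(F)<1.$$
So the pattern group $\Gamma_n'$ has a ground state $f_n$.

The function $u_n=f_n\circ\Phi_n$ is $\Gamma_n$-invariant. Its Rayleigh quotient is at most $L^{16}\lambda_0(F)$, and $\int_{Q_n/F}u_n^2\ge L^{-3}$. By (4),
$$A\int_Zu_n^2\ge L^{-3}\big(\lambda_\alpha-L^{16}\lambda_0(F)\big)>0 .$$
By (3) and (F4), the sets $\Phi_n(Z)$ lie in one compact set. So the $f_n$ satisfy (c).

Apply Lemma 3 to the groups $\Gamma_n'$ and $\Gamma=F^\nu$. Condition (a) follows from (3). By (2) and (3), the diameters of the discs of $w_n\mathcal D^{(n)}$ tend to zero uniformly. Thus any compact subset of $\mathbb H^3$ lies in the interior of $Q(w_n\mathcal D^{(n)})$ for large $n$. Together with (F2), this gives (b).

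We conclude that $\liminf\lambda_0(\Gamma_n')\ge\lambda_0(F^\nu)$, which is (ii). ∎

## 6. Removing the cusps

**Lemma 6.** *Every pattern $\mathcal D$ of order $\infty$ is the limit, as $k\to\infty$, of patterns $\mathcal D_k$ of order $k$ for the same base group.*

*Proof.* Represent each disc by a unit spacelike vector $v_D\in\mathbb R^{3,1}$. Neighbours satisfy $\langle v_D,v_{D'}\rangle=-1$. Consider the finite-dimensional manifold of $F$-equivariant assignments of unit spacelike vectors to the discs. On it, consider the map that records one inner product for each orbit of pairs of neighbours. We claim that this map is a submersion at $\mathcal D$.

A covector annihilating the image of its differential is a family of symmetric $F$-invariant weights $\omega_{DD'}$ such that, for every $D$,
$$\sum_{D'\sim D}\omega_{DD'}v_{D'}\in\mathbb Rv_D .$$
The sum runs over the three neighbours of $D$. The vector $\sum_{D'\sim D}\omega_{DD'}(v_D+v_{D'})$ is then both parallel and orthogonal to $v_D$, so it vanishes. The three vectors $v_D+v_{D'}$ are null and represent three distinct points of tangency. They are therefore linearly independent, and $\omega=0$. This proves the claim.

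By the implicit function theorem, for large $k$ there are assignments converging to the original one in which all these inner products equal $-\cos(\pi/k)$. By (F2), the discs stay in $\Omega(F)$, and no new intersections or triple points appear. ∎

Now suppose $F$ is packable, and call the discs of its packing *white*. Each interstice lies in a closed *black* disc whose boundary passes through its three vertices. This black disc is contained in the union of the interstice and the three adjacent white discs. It is orthogonal to those three and meets no other white disc.

Inside a white disc, viewed as a hyperbolic plane, the incident black discs cut out an ideal polygon. Two black discs meet only at a common vertex of their interstices, where they are tangent. So the black discs form a pattern of order $\infty$, which we call a *dual pattern*.

Inscribing a new white disc in each interstice replaces the dual pattern by its refinement. Hence **every refinement of a dual pattern is a dual pattern**.

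**Lemma 7.** *Every dual pattern $\mathcal D$ is the limit, as $k\to\infty$, of patterns $\mathcal D_k$ of order $k$ such that every torsion-free orientation-preserving subgroup of finite index in $\Gamma(\mathcal D_k)$ is round.*

*Proof.* **Step 1: a lattice.** As in [Bk], remove from $\mathbb H^3$ the half-spaces over all black and white discs. What remains is a right-angled polyhedron. Its closure in $X_F$ meets the sphere only at points of tangency. Each such point $p$ lies on two black discs $D,D'$ and two white discs $C,C'$, and is an ideal vertex with rectangular cross-section.

Thus $F$ and the black and white reflections generate a lattice $\widetilde\Pi$, which is the semidirect product of a right-angled Coxeter group and $F$. Its cusps correspond to the $F$-orbits of points $p$, and
$$\operatorname{Stab}(p)=\langle r_D,r_{D'}\rangle\times\langle r_C,r_{C'}\rangle .$$

Map $\widetilde\Pi$ onto $(\mathbb Z/2)^2$ by sending $F$ to 0, black reflections to $(1,0)$ and white reflections to $(0,1)$. The kernel $\Pi$ preserves orientation. It is torsion-free, because each point of the polyhedron lies on at most one mirror of each colour.

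Each $\operatorname{Stab}(p)$ surjects onto $(\mathbb Z/2)^2$. So the cusps of $\Pi$ also correspond to the $F$-orbits of points $p$. The element $a_p=r_Dr_{D'}$ is a primitive peripheral element of $\Pi$. Since $\widetilde\Pi=\Pi\cdot\operatorname{Stab}(p)$, every $\widetilde\Pi$-conjugate of $a_p$ is $\Pi$-conjugate to $a_p^{\pm1}$.

**Step 2: filling.** By (F6), there are representations $\rho_k$ of $\Pi$, converging to the inclusion, with
$$\operatorname{tr}^2\rho_k(a_p)=4\cos^2(\pi/k)\quad\text{for all }p.$$
For $g\in\widetilde\Pi$, the representations $x\mapsto g^{-1}\rho_k(gxg^{-1})g$ also converge to the inclusion. They have the same coordinates as $\rho_k$, because these coordinates are real. Hence there are isometries $g_k\to g$ with
$$\rho_k(gxg^{-1})=g_k\,\rho_k(x)\,g_k^{-1}\qquad(x\in\Pi).$$
Applying this to four coset representatives shows that, for large $k$, such a $g_k$ exists for every $g\in\widetilde\Pi$.

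For large $k$, the group $\rho_k(\Pi)$ contains four loxodromics whose attracting fixed points do not lie on a circle. Its centralizer in $\mathrm{Isom}(\mathbb H^3)$ is therefore trivial, and $g_k$ is unique. So $g\mapsto g_k$ extends $\rho_k$ to a representation of $\widetilde\Pi$, and these extensions converge to the inclusion.

An involution close to a reflection is a reflection. We thus obtain black and white discs $D_k\to D$ and $C_k\to C$, equivariant under $F_k=\rho_k(F)$. By the trace condition, neighbouring black discs meet at angle $\pi/k$. Incident black and white discs remain orthogonal, because their reflections commute. By (F2), disjoint discs remain disjoint and no triple points of black discs appear. So the black discs form a pattern $\mathcal D_k$ of order $k$, and $\mathcal D_k\to\mathcal D$.

**Step 3: the new black and white discs cover $\Omega(F_k)$.** By compactness and (F2), it suffices to show that each point of $\Omega(F)$ has a neighbourhood that is covered for all large $k$. This is clear unless the point is a point of tangency $p$, since every other point is interior to a black or white disc.

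The complement of the four discs $D,D',C,C'$ through $p$ is a curvilinear rectangle $R$, and $p\notin\overline R$. Its corners are transverse intersections. So the complement of the four perturbed discs has a component $R_k$ converging to $R$.

Send the two points of $\partial D_k\cap\partial D_k'$ to $0$ and $\infty$. The complement of $D_k\cup D_k'$ becomes a sector. By orthogonality, $\partial C_k$ and $\partial C_k'$ become circles centred at 0. The complement of the four discs is therefore connected, so it equals $R_k$. It misses a fixed neighbourhood of $p$, as required.

**Step 4: roundness.** The black discs meeting a white disc $C_k$ form a cyclic chain orthogonal to $\partial C_k$. They cut out a compact polygon with angles $\pi/k$ in the hyperbolic plane $\operatorname{int}C_k$. This polygon meets the interior of no black disc, so it lies in $\Omega(\Gamma(\mathcal D_k))$.

The reflections in its sides tile $\operatorname{int}C_k$ and generate a group with limit set $\partial C_k$. Thus $\operatorname{int}C_k$ is a component of $\Omega(\Gamma(\mathcal D_k))$.

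Every component has a translate that meets $\Omega(F_k)$ outside the black discs. By Step 3, that translate is the interior of a white disc. So all components are round discs, and there are infinitely many. The group is convex cocompact because $k<\infty$. Hence each subgroup in the statement has a compact three-dimensional convex core with totally geodesic boundary. ∎

Finally, deformations can be carried through the filling.

**Lemma 8.** *Let $\mathcal D_k\to\mathcal D$, and let $\mu$ be $\Gamma(\mathcal D)$-invariant with $\|\mu\|_\infty\le1$. There are $\Gamma(\mathcal D_k)$-invariant coefficients $\mu_k$ with $\|\mu_k\|_\infty\le1$ such that, for $0<t<1$,*
$$\limsup_k\delta\big(\Gamma(\mathcal D_k)^{t\mu_k}\big)\le\delta^+\big(\Gamma(\mathcal D)^{t\mu}\big).$$

*Proof.* Let $V$ be the fundamental domain on the sphere from §4. By (F2), each compact subset of $V$ has pairwise disjoint $\Gamma(\mathcal D_k)$-translates for large $k$. Choose compact sets $V_k$ exhausting $V$ so slowly that $V_k$ has this property for $\Gamma(\mathcal D_k)$. Let $\mu_k$ equal $\mu$ on $V_k$, extend it invariantly to the orbit of $V_k$, and set it equal to zero elsewhere.

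Given $\gamma\in\Gamma(\mathcal D)$, choose $\gamma_k\in\Gamma(\mathcal D_k)$ converging to $\gamma$. The area of the symmetric difference of $\gamma_kV_k$ and $\gamma V$ tends to zero, and
$$(\gamma_k)_*(\mu\mathbf 1_{V_k})\to\gamma_*(\mu\mathbf 1_V)\quad\text{in }L^1.$$
So $\mu_k\to\mu$ in measure on each $\gamma V$. The union of these sets has full measure, so $\mu_k\to\mu$ in measure on the sphere.

By (F3), $w^{t\mu_k}\mathcal D_k\to w^{t\mu}\mathcal D$. Now apply Proposition 4. ∎

## 7. Proofs of the theorems

*Proof of Theorem B.* The function $\sigma$ is continuous on $QC(F)$, because $\delta$ is $C^1$ and the Teichmüller norm is continuous. By (F5), after moving $F$ slightly and decreasing $\varepsilon$, we may assume that $F$ is packable. Let $\mathcal D$ be a dual pattern for $F$, and put
$$\beta=\max\{\alpha,\delta(F')\}+\varepsilon.$$
We make four choices in order.

**A small deformation.** Choose an $F$-invariant $\mu$ with $\|\mu\|_\infty\le1$ and
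$$-\frac d{dt}\Big|_{t=0}\log\delta(F^{t\mu})>\sigma(F)-\varepsilon.$$
Take $\tau$ from Proposition 5(ii). Choose first $t\in(0,\tau)$ and then $\eta\in(0,\varepsilon)$ so small that $\delta(F^{t\mu})>1$ and
$$\frac1t\left(\frac{\delta(F)-\eta}{\delta(F^{t\mu})+\eta}-1\right)-\frac{2t}{1-t}>\sigma(F)-\varepsilon .\tag{5}$$

**A first refinement.** Write $F'=F^\nu$. By (3) and (F2), we can fix $m$ with $\delta(F^{\nu^{(m)}})<\beta$. The family
$$\mathcal E=w^{\nu^{(m)}}\mathcal D^{(m)}$$
is a pattern of order $\infty$ for $F^{\nu^{(m)}}$. It is isomorphic to $\mathcal D^{(m)}$.

**A second refinement.** For $n\ge m$, the patterns $\mathcal A=\mathcal D^{(n)}$ and $\mathcal B=\mathcal E^{(n-m)}$ are isomorphic. We refine $\mathcal E$ after deforming, so the blocks added to it are exact Apollonian blocks, however large the deformation was.

Apply Proposition 5(i) to $\mathcal D$ and to $\mathcal E$, and apply Proposition 5(ii) to $\mathcal D$ and $t\mu$. This lets us fix $n$ with
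$$\delta(\Gamma(\mathcal A))<\delta(F)+\eta,\qquad \delta(\Gamma(\mathcal B))<\beta,\qquad \delta\big(\Gamma(\mathcal A)^{t\mu^{(n)}}\big)<\delta(F^{t\mu})+\eta .$$
All three right-hand sides exceed 1.

**A filling.** Since $\mathcal A$ is a dual pattern, Lemma 7 gives $\mathcal A_k\to\mathcal A$, with base groups $F_k\to F$. Lemma 6 gives $\mathcal B_k\to\mathcal B$. Apply Lemma 8 to $\mathcal A_k\to\mathcal A$ and $\mu^{(n)}$ to obtain coefficients $\mu_k$. For large $k$, Proposition 4, Lemma 8 and (F2) give
$$\delta(F)-\eta<\delta(F_k)\le\delta(\Gamma(\mathcal A_k))<\delta(F)+\eta,$$
$$\delta(\Gamma(\mathcal B_k))<\beta,\qquad\delta\big(\Gamma(\mathcal A_k)^{t\mu_k}\big)<\delta(F^{t\mu})+\eta .$$
Fix such a $k$.

By Selberg's lemma, $\Gamma(\mathcal A_k)$ has a torsion-free orientation-preserving subgroup $G$ of finite index. By Lemma 7, $G$ is round.

The patterns $\mathcal A_k$ and $\mathcal B_k$ are isomorphic and have the same finite order. Let $G'<\Gamma(\mathcal B_k)$ be the image of $G$ under the induced isomorphism. It is a base group, so by (F7) we may take $G'\in QC(G)$.

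Passing to finite index does not change $\delta$. Thus $|\delta(G)-\delta(F)|<\varepsilon$ and $\delta(G')<\beta$. Moreover,
$$\frac{\delta(G)}{\delta(G^{t\mu_k})}>\frac{\delta(F)-\eta}{\delta(F^{t\mu})+\eta}.$$
Lemma 1 and (5) now give $\sigma(G)>\sigma(F)-\varepsilon$. ∎

*Proof of Theorem A.* Let $F'$ be a Fuchsian group uniformizing a closed surface of genus two, so that $\delta(F')=1$. The supremum of $\delta$ on the quasi-Fuchsian space $QC(F')$ is 2. Indeed, its boundary contains geometrically infinite groups, these have limit sets of dimension 2, and dimension is lower semicontinuous under algebraic convergence [BJ].

By connectedness, the open set
$$\{F\in QC(F'):\ \delta(F)>\alpha,\ |\delta(F)-d|<\varepsilon/2\}$$
is nonempty. Since $\delta$ is real analytic and nonconstant, this set contains a group $F$ with $\sigma(F)>0$. Apply Theorem B to $F$ and $F'$, with error $\frac12\min\{\varepsilon,\sigma(F)\}$. ∎

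## 8. The universal lower bound

*Proof of Proposition C.* Let $M$ be the convex core of $\mathbb H^3/G$, and put $x=|\chi(\partial M)|$. Let $v$ be the volume of the convex core of $N=\mathbb H^3/G'$, and let $\ell$ be the length of its bending lamination. We use three known inequalities:
$$v-\frac\ell2\ge\operatorname{vol}(M),\qquad\operatorname{vol}(M)\ge\frac{v_8}{2}\,x,\qquad\ell\le6\pi x .$$
The first combines [Mz, Theorem A] with [St]. The second is Miyamoto's inequality [Mi], where $v_8=3.6638\ldots$ is the volume of the regular ideal octahedron. The third holds whenever the boundary is incompressible [BBB].

Let $r$ be the distance to the convex core of $N$. The level set at distance $r>0$ has area
$$2\pi x\cosh^2r+\ell\sinh r\cosh r.$$
For $1<s<2$, the function $f=(\cosh r)^{-s}$ therefore lies in $H^1(N)$. Put $J=\int_0^\infty(\cosh r)^{-2s}\,dr$, so that $J\le1$. Integrating the derivative of $\sinh r\,(\cosh r)^{1-2s}$ gives
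$$(2s-2)\int_0^\infty(\cosh r)^{2-2s}\,dr=(2s-1)J .$$
Use this identity for the first term of the area, and the substitution $u=\cosh r$ for the second. We obtain
$$\begin{aligned}\int_N\big(|\nabla f|^2-s(2-s)f^2\big)&=s\Big[2\pi x(s-1)J+\frac\ell2-(2-s)v\Big]\\&\le sx\Big[5\pi(s-1)-(2-s)\frac{v_8}2\Big].\end{aligned}$$
At $s=1.1$, the last bracket is less than $1.58-1.64<0$. Hence $\lambda_0(G')<s(2-s)$, and (F1) gives $\delta(G')>1.1$. ∎

The infimum of $\delta$ over all quasiconformal deformations of all round groups therefore lies in $[1.1,\alpha]$. We do not know whether it equals $\alpha$.
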